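\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\tL}{\tilde L}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Stratified bundles and symmetric differentials]{Stratified Bundles and Symmetric Differentials\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

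\begin{abstract}
A complex projective manifold with a flat connection of infinite monodromy has a non-zero symmetric differential, by a theorem of Brunebarbe, Klingler and Totaro. We prove the counterpart over an arbitrary algebraically closed field of positive characteristic. On a smooth projective variety without symmetric differentials, every stratified bundle and every numerically flat bundle becomes trivial on a finite \'etale covering. The tools are a bound for the degree growth of the Verschiebung on moduli of bundles, and the reduction of a stratified bundle at the places of a function field of constants.
\end{abstract}

\maketitle

\section{Introduction and summary}

Throughout, $X$ is a smooth, connected, projective variety of dimension $d\geq1$ over an algebraically closed field $k$ of characteristic $p>0$, and $F$ is its absolute Frobenius. A {\it stratified bundle} on $X$ is a vector bundle with an action of the sheaf $\cD_X$ of all differential operators. By a theorem of N.~Katz \cite[Theorem~1.3]{Gi}, this amounts to a sequence of bundles $E_n$ with isomorphisms $F^*E_{n+1}\cong E_n$. The Tannaka group of a stratified bundle, its {\it differential Galois group}, is a reduced linear algebraic group \cite[Corollary~12]{dS}. A vector bundle is {\it numerically flat} if it and its dual are nef. Stratified bundles take the place of complex flat connections, and numerically flat bundles that of extensions of unitary ones, see \cite{Es,La2}.

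A {\it symmetric differential} is a section of $S^m\Omega^1_X$ for some $m\geq1$. H.~Esnault asked whether a complex projective manifold with infinite fundamental group has a non-zero symmetric differential. D.~Arapura \cite{Ar} proved this when there is a non-rigid representation. Y.~Brunebarbe, B.~Klingler and B.~Totaro \cite{BKT} proved it when there is any linear representation with infinite image. Their proof rests on harmonic maps and on the curvature of period domains. These tools are missing for the corresponding problem in characteristic $p$:

\begin{Question}\label{Q}
Suppose that $X$ carries a stratified bundle with infinite differential Galois group. Does $X$ have a non-zero symmetric differential?
\end{Question}

{\it The answer is positive}, for every $k$ and every $p$, and the same holds for numerically flat bundles.

\begin{Theorem}\label{main}
Suppose that
\begin{equation}
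H^0(X,S^m\Omega^1_X)=0\quad\text{for all } m\geq1. \tag{N}
\end{equation}
\begin{enumerate}
\item Every stratified bundle on $X$ becomes trivial on a finite \'etale covering. In particular its differential Galois group is finite.
\item Every numerically flat bundle on $X$ becomes trivial on a finite \'etale covering.
\item For each $r$, the group $\pi_1^{\rm et}(X)$ has only finitely many irreducible representations over $k$ of dimension $r$ with open kernel.
\end{enumerate}
\end{Theorem}

Thus under (N) the stratified fundamental group, the S-fundamental group scheme of \cite{La2} and Nori's fundamental group scheme all coincide with $\pi_1^{\rm et}(X)$.

\begin{Corollary}\label{cor}
If $\pi_1^{\rm et}(X)$ has a continuous representation with infinite image over a local field of characteristic $p$, then $X$ has a non-zero symmetric differential.
\end{Corollary}

The earlier results known to us have other hypotheses. H.~Esnault and V.~Mehta \cite{EM} show that stratified bundles are trivial if $\pi_1^{\rm et}(X)$ is trivial. A.~Langer \cite{La2} compares the stratified and the S-fundamental group when all subsheaves of $\Omega^1_X$ have negative slope. Isocrystals are studied under a similar slope condition in \cite{ESh}, and on abelian varieties in \cite{Ts}. Such a slope condition prevents Frobenius from destabilizing bundles. Condition (N) gives no such control, and the destabilized bundles are in fact our source of differentials.

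We do not prove that (N) forces $\pi_1^{\rm et}(X)$ to be finite. By Theorem~\ref{main}(1), that would follow from a positive answer to the last question in \cite{Es}.

Section~\ref{s2} collects direct consequences of (N). In Section~\ref{s3} we use the periodic point method of \cite{EM} to replace a counterexample by a subvariety $T$ of a moduli space of bundles. The Verschiebung acts birationally on $T$, and {\it its degrees grow more slowly than those of Frobenius} (Proposition~\ref{growth}).

In Section~\ref{s4} a curve $B$ in $T$ yields a stratified bundle $E$ over the field of constants $k(B)$. By the degree bound, $E$ has sections on inseparable coverings of $X$ with very small poles. On the other hand, the direct images of $E$ on $X$ are strictly negative. Here we use an elementary substitute for the Shafarevich map of \cite{Ko}.

In Section~\ref{s5} these two facts force the reductions of $E$ at points of $B$ to contain positive subsheaves. Differential operators map these subsheaves into symmetric powers of $\Omega^1_X$. This step has the same shape as the construction of Viehweg and Zuo \cite{VZ}, with the stratification in place of a Higgs field. The non-vanishing that it needs comes from a linear disjointness argument in the spirit of \cite{dJ}.

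\section{Varieties without symmetric differentials}\label{s2}

From now on $X$ satisfies (N). The hypothesis and the conclusions of Theorem~\ref{main} are insensitive to extension of $k$, so {\it we assume that $k$ is uncountable}. Then {\it compactness} holds: countably many constructible conditions on countably many $k$-points can be satisfied if every finite subset of them can. We may assume $d\geq2$, since otherwise $X=\mathbb P^1$.

\subsection{\'Etale trivial bundles}

Let $\pi\colon X'\to X$ be finite and surjective with $X'$ normal. Let $\mathcal L\to\pi^*S^m\Omega^1_X$ be a non-zero map from a reflexive sheaf of rank one. Taking the norm in the symmetric algebra gives a non-zero map
\begin{equation}\label{norm}
\operatorname{Nm}\mathcal L\longrightarrow S^{m\deg\pi}\Omega^1_X .
\end{equation}
In particular, (N) passes to finite \'etale coverings. We call a bundle {\it \'etale trivial} if it becomes trivial on such a covering.

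\begin{Lemma}\label{et}\quad
\begin{enumerate}
\item $\Hom(E,E'\otimes\Omega^1_X)=0$ for \'etale trivial $E$, $E'$.
\item Extensions of \'etale trivial bundles are \'etale trivial.
\item If $F^*E$ is \'etale trivial, then so is $E$, and the Jordan--H\"older factors of $F^*E$ determine those of $E$.
\item A stratified bundle with \'etale trivial underlying bundle becomes trivial on a finite \'etale covering.
\item There are only finitely many numerically trivial line bundles on $X$.
\end{enumerate}
\end{Lemma}

\begin{proof}
A finite \'etale covering $X'$ has no $1$-forms. This gives (1), and (5) follows from the injectivity of the pull back of $1$-forms from the Albanese variety \cite{Ig}. It also makes $F$ injective on $H^1(X',\cO)$. So this space is spanned by Artin--Schreier classes, which gives (2).

A trivial bundle on $X'$ has only one connection. By Cartier descent, $E$ is therefore trivial on any $X'$ on which $F^*E$ is trivial. For Galois $X'$, such bundles correspond to representations of the Galois group, and $F^*$ to the Frobenius twist. This gives (3). In (4), all $E_n$ are trivial on one $X'$, and there the isomorphisms $F^*E_{n+1}\cong E_n$ are constant matrices.
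\end{proof}

\subsection{Stratifications on a fixed bundle}

\begin{Lemma}\label{count}
Up to isomorphism, only countably many irreducible stratified bundles have a given underlying vector bundle.
\end{Lemma}

\begin{proof}
Let $W$ be a stratified bundle, $e\in H^0(X,W)$ and $e^\vee\in H^0(X,W^\vee)$. The linear form
\[
D\mapsto\langle e^\vee,De\rangle-D(1)\langle e^\vee,e\rangle
\]
on $\cD_X$ vanishes in order zero. If $N$ were the least order in which it does not vanish, it would give a non-zero section of $(\cD_{\leq N}/\cD_{\leq N-1})^\vee=S^N\Omega^1_X$. So it is zero. Hence $e^\vee$ is horizontal on the stratified subbundle $\cD_Xe$. In the fibre at a base point this gives $\langle e^\vee,he\rangle=\langle e^\vee,e\rangle$ for all $h$ in the differential Galois group.

Now let $G$, $G'$ be irreducible stratifications on the same bundle, and let $H$ be the differential Galois group of $G\oplus G'$. Take $W=\mathcal Hom(\wedge^sG,\wedge^sG')$, with $e$ the identity and $e^\vee$ the trace, for all $s$. We find that $g'g^{-1}$ is unipotent for every $(g,g')\in H(k)$.

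So the $k$-points of the kernel of $(g,g')\mapsto g$ form a unipotent normal subgroup. It acts trivially on the irreducible representation $G'$ of the reduced group $H$. The kernel is therefore infinitesimal, and some Frobenius twist $F^{n*}G'$ is an irreducible representation of the differential Galois group of $G$. There are countably many of these, and $F^{n*}G'$ determines $G'$.
\end{proof}

\section{The Verschiebung}\label{s3}

\subsection{Periodic points}

Fix a polarization of $X$. Let $M_r$ be the projective moduli scheme \cite{La1} of Gieseker semistable sheaves with the Hilbert polynomial of $\cO_X^r$ and numerically trivial determinant. Consider the open set of points all of whose representatives are locally free, with Frobenius pull back again representing a point of $M_r$. On this set, $[E]\mapsto[F^*E]$ is a $k$-morphism $\Phi$. It is the composite of the {\it Verschiebung} $V$, induced by the $k$-morphism $X^{1/p}\to X$, with the Frobenius $M_r^{1/p}\to M_r$. In particular $d\Phi=0$. We identify $M_r^{1/p}$ with $M_r$ as a scheme. Then $V$ is a semilinear self-map which agrees with $\Phi$ on closed points.

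A point is called {\it flat} if all iterates of $\Phi$ are defined there. By \cite[Theorem~4.1 and Section~5]{La2}, a sheaf representing a point of $M_r$ is strongly slope semistable if and only if it is a numerically flat bundle. Its Jordan--H\"older factors are then slope stable and numerically flat. So the flat points are exactly the classes of numerically flat bundles.

The stable factors of a periodic point are periodic, hence \'etale trivial \cite[Satz~1.4]{LS}. Thus the stable periodic points $y$ correspond to the irreducible representations $\rho_y$ of Theorem~\ref{main}(3).

A closed set $Z$ is called {\it invariant} if $\Phi$ is defined on a dense open subset of $Z$ and maps it densely into $Z$. Then $\Phi$ permutes the components of $Z$. For a forward or backward orbit of a point or of a curve, the closures of the tails become constant, and their common value is invariant. The following is a variant of \cite[Theorem~3.14]{EM}.

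\begin{Lemma}\label{hru}
Let $Z$ be a non-empty reduced $k$-scheme of finite type, with a dominant rational self-map $\Phi$ such that $d\Phi=0$. Every dense open subset $Z'\subset Z$ contains a periodic orbit.
\end{Lemma}

\begin{proof}
We may assume that $Z'$ is smooth and that $\Phi$ is regular on it. Spread everything out over a finitely generated subring of $k$. Hrushovski's theorem \cite{Hr}, \cite[Theorem~0.1 and Corollary~0.4]{Va} gives a periodic orbit inside $Z'$ on a closed fibre, say of period $n$. As $d\Phi=0$, the fixed scheme of $\Phi^n$ is \'etale over the base at a point of this orbit. So that point lifts to a $k$-point.
\end{proof}

\begin{Lemma}\label{red}
Suppose that $M_r$ has finitely many periodic points. Then numerically flat bundles of rank $r$ are \'etale trivial, and so are the underlying bundles of irreducible stratified bundles of rank $r$.
\end{Lemma}

\begin{proof}
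By Lemma~\ref{hru}, invariant sets are finite. So a flat point has a periodic forward image, and Lemma~\ref{et}(2),(3) apply. For an irreducible stratified bundle $(E_n)$, the $E_n$ with $n\gg0$ are stable and form a backward orbit in $M_r$ \cite[Corollary~2.2, Proposition~2.3]{EM}. The closure of a tail is finite and invariant, so these $E_n$ are periodic.
\end{proof}

By Lemma~\ref{et}(2),(4), {\it Theorem~\ref{main} will follow once we show that every $M_r$ has finitely many periodic points.}

\subsection{A minimal counterexample}

Suppose this fails. Choose a counterexample $(X,r)$ with $r$ minimal among all varieties satisfying (N). Minimality has two consequences.
\begin{enumerate}
\item[(a)] Flat points of $M_r$ which are not stable are \'etale trivial, by Lemmas~\ref{red} and~\ref{et}(2). Only finitely many of them are periodic.
\item[(b)] On a given open subgroup of $\pi_1^{\rm et}(X)$, almost all $\rho_y$ remain irreducible. Indeed, the exceptions embed in representations induced from finitely many irreducible ones of smaller dimension.
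\end{enumerate}
Here and below, ``almost all'' means all but finitely many.

The closure of the set of periodic points is invariant and infinite. Choose an irreducible closed subset of $M_r$, of minimal positive dimension among those which are invariant under a power $\Phi^a$. Let $T$ be its normalization and put $q=p^a$. {\it From now on $F$, $\Phi$ and $V$ denote the $a$-th iterates.}

Let $U_n\subset T$ be the open set on which the $an$ steps of $\Phi^n$ are defined, and put $U=U_1$. The stable periodic points are dense in $T$, by Lemma~\ref{hru} and (a). Let $O$ be the set of flat points $y_0\in T$ which have an infinite chain of preimages $y_n\in U$, with $V(y_{n+1})=y_n$.

\begin{Proposition}\label{iso}
The map $V\colon U\to T$ is birational, and it is a local isomorphism at every point of $O$.
\end{Proposition}

\begin{proof}
Consider the stable bundles whose first $a$ pull backs $E'$ by the $p$-Frobenius are stable and satisfy $\Hom(E',E'\otimes\Omega^1_X)=0$. They form an open set, which contains the stable periodic points. On this set $V$ is injective by Cartier descent. It is also injective on tangent spaces, because at each step the kernel of $H^1(\mathcal End\,E)\to H^1(\mathcal End\,E')$ is a subquotient of $\Hom(E',E'\otimes\Omega^1_X)$. So $V$ is birational.

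Let $R\subset U$ be the closed set where $V$ is not quasi-finite. By Zariski's main theorem, $V$ is a local isomorphism outside $R$. By Lemma~\ref{et}(3), $V(R)$ contains no \'etale trivial point. In particular $R$ contains no periodic point. Suppose that $y_0\in O\cap R$, with chain $(y_n)$.

Assume first that, for some $g$, any $g$ consecutive terms of the chain include a point of $R$. Let $Z$ be the closure of a late tail. Every point of $Z\cap U_g$ then has one of its first $g$ iterates in $R$. By Lemma~\ref{hru}, $R$ contains a periodic point, which is impossible.

So the chain has arbitrarily long runs outside $R$. By compactness, we can choose a new flat $y_0\in R$ with a chain such that $y_n\notin R$ for all $n\geq1$. Then every $V^{-n}$ is regular near $y_0$, with values in $U$. Take a curve in $U$ through $y_0$ which is contracted by $V$. All but countably many of its points have an infinite chain of preimages.

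The flat point $V(y_0)$ is not \'etale trivial, so by (a) it is a stable bundle. All its preimages are then stable too. The chains give uncountably many non-isomorphic irreducible stratifications on this bundle, which contradicts Lemma~\ref{count}.
\end{proof}

\subsection{Growth of degrees}

Let $B\to T$ be a non-constant morphism from a smooth projective curve. We assume that its image contains a {\it very general} point, that is, a point outside a countable union of proper closed sets. Then the iterates of the curve under $V^{\pm1}$ are defined, and none of them lies in any of the countably many proper closed subsets of $T$ that occur below. Let $\gamma_n\colon B\to T$ extend $V^n|_B$, and let $h_n$ be its degree for a fixed ample line bundle.

\begin{Proposition}\label{growth}
One has $h_n=o(q^n)$.
\end{Proposition}

\begin{proof}
For a proper closed set $Z\subset T$, let $i_n(Z)$ be the degree of the scheme $\gamma_n^{-1}(Z)$. Call $Z$ {\it negligible} if $i_n(Z)=o(q^n)$.

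(1) {\it The closed set $Z_j$ where $F^{j*}E$ is not slope semistable is negligible.} Let $C\subset X$ be a smooth complete intersection curve of high degree. Let $T_C$ be the open set of points whose representatives are locally free along $C$ and semistable on $C$. It contains the flat points. By \cite{MR}, finitely many sets $T_C$ cover $T$.

The determinant is constant on $T$ by Lemma~\ref{et}(5). So restriction maps $T_C$ to the moduli space $SU_C$ of semistable bundles with fixed determinant, whose Picard group is $\mathbb Z$ \cite{Ho}. By \cite{Fa}, there are bundles $G_1,\dots,G_l$ on $C$ of equal rank and degree such that $E$ is semistable if and only if $H^*(C,E\otimes G_i)=0$ for some $i$. Their theta functions $\theta_{G_i}$ generate an ample line bundle $\Theta$ on $SU_C$. We have $V^{j*}\theta_{G_i}=\theta_{F^j_*G_i}$. These are sections of $\Theta^{q^j}$, and their common zeros are the bundles destabilized by $F^j$.

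Let $h^C_n$ be the $\Theta$-degree of the map $B\to SU_C$ induced by $\gamma_n$. The base divisor on $B$ of the above sections has degree $q^jh_n^C-h^C_{n+j}\geq0$. So $q^{-n}h_n^C$ is non-increasing and converges, and this degree is $o(q^n)$.

At a point of $Z_j\cap T_C$, the sheaf $F^{j*}E$ is unstable on a general deformation of $C$, and hence on $C$. So the sections vanish on $Z_j\cap T_C$, and
\[
i_n(Z_j)\leq\sum_C\big(q^jh_n^C-h^C_{n+j}\big)=o(q^n).
\]

(2) {\it A closed set $Z$ which does not meet $O$ is negligible.} By compactness, $T\setminus U_m$ lies in some $Z_j$, so it is negligible. Again by compactness, $V^n(U_m)\cap Z=\varnothing$ for some $n\leq m$. On the closure of the graph of $V^n$, the preimage of $Z$ then lies in the preimage of $T\setminus U_m$. The Nullstellensatz gives a constant $c$ with $i_{j+n}(Z)\leq c\,i_j(T\setminus U_m)$ for all $j$.

(3) Choose $C$ such that $T_C\to SU_C$ is generically finite. For this it suffices that $H^1(X,\mathcal End\,E)\to H^1(C,\mathcal End\,E)$ be injective at a stable periodic point which is smooth on the image of $T$ in $M_r$. That holds for large degrees, by the Enriques--Severi--Zariski lemma. Take a smooth projective alteration $T'\to T$ on which the map to $SU_C$ is regular. The pull back $\lambda$ of $\Theta$ to $T'$ is big, so $h_n=O(h^C_n)$.

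By Proposition~\ref{iso}, $V^{-n}$ is regular on a neighbourhood of $O$ and preserves $O$. Since $V^{n*}\Theta\cong\Theta^{q^n}$, the bundle $\Theta$ is a $q^n$-th power on a neighbourhood of $O$.

Let $\Sigma\subset{\rm NS}(T')$ be generated by the prime divisors whose image misses $O$. Then $\lambda$ is infinitely $q$-divisible in the finitely generated group ${\rm NS}(T')/\Sigma$. So a positive multiple of $\lambda$ is numerically equivalent to a finite combination of such divisors. Lift $\gamma_n$ to $T'$ after a finite covering of $B$, and intersect. By (2) we obtain $h_n^C=o(q^n)$.
\end{proof}

\section{A stratified bundle over a function field}\label{s4}

\subsection{Degrees}

Put $L=k(X)$ and fix an algebraic closure $\bar L$. A {\it place} of $\bar L$ is an extension of the valuation of a prime divisor of $X$. We order $\Pic(X)\otimes\mathbb Q$ by declaring $\delta\geq0$ if a positive multiple of $\delta$ is effective.

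Let $\mathcal V$ be a vector bundle on a {\it big} open subset of $X$, that is, one with complement of codimension at least two. At each place, $\mathcal V\otimes\bar L$ has a lattice of {\it integral} vectors, and any subquotient $N$ inherits such lattices. If $N$ is defined over a finite extension $L'$, they form a reflexive sheaf on the normalization $X_{L'}$ of $X$ in $L'$. Define $\deg N\in\Pic(X)\otimes\mathbb Q$ to be the push forward of its first Chern class, divided by $[L':L]$.

The degree is additive in exact sequences and invariant under Galois conjugation. If an isomorphism $N\to N'$ preserves integrality, then $\deg N\leq\deg N'$.

A point $z\in\mathbb P^n(\bar L)$ is a line in $\bar L^{n+1}$, and we put $\hgt(z)=-\deg z$. A rational map $\phi$ of projective varieties given by forms of degree $c$ satisfies $\hgt(\phi(z))\leq c\hgt(z)$ outside the base locus.

\subsection{The base of the family}

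A {\it carrier} is a diagram $X\leftarrow Y\to S$ of dominant rational maps of varieties with the following property: for almost all stable periodic $y\in T$, the restriction of $\rho_y$ to the absolute Galois group of $k(Y)$ comes from that of $k(S)$. For example $X\leftarrow X\to X$ is a carrier. The property persists on a very general subvariety of $Y$ which dominates $X$.

Choose a carrier with $\dim S$ minimal. Then $\dim S\geq1$, since there are infinitely many $\rho_y$. After cutting by very general hyperplanes and passing to coverings and models, we may assume:
\begin{itemize}
\item $Y$ and $S$ are normal and projective, and $Y\to X$ is a generically finite morphism;
\item $f\colon Y\to S$ is a morphism with normal, integral geometric generic fibre;
\item the numerically trivial line bundles of $X$ become trivial on $Y$.
\end{itemize}
Fix a very ample effective divisor $A$ on $S$. Let $\Lambda$ be the push forward of $f^*A$ to $X$, divided by the degree of $Y\to X$. It is effective and non-zero. Let $L_1/L$ be a finite Galois extension whose perfect closure $\tL$ contains $k(Y)$.

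\begin{Lemma}\label{minimal}
Let $X\leftarrow Z\to Z'$ be a carrier such that $Z\to X$ factors through a dominant map $Z\to Y$. Then $k(S)$ is algebraic over $k(Z')$.
\end{Lemma}

\begin{proof}
Otherwise the image of $Z$ in $S\times Z'$ has generic fibre of dimension $a'\geq1$ over $Z'$. Take a very general point of $Z$, and a very general linear section $S'\subset Z'$ of dimension $\dim S-a'$ through its image. Let $Z''$ be the component of the preimage of $S'$ through the chosen point. A dimension count shows that $Z''$ dominates $S$.

On $Y$, almost all $\rho_y$ come from representations $\rho_y'$ on $S$. On $Z$, and hence on $Z''$, these $\rho'_y$ come from the base. So a dominant component of $Y\times_SZ''$, with its maps to $X$ and $S'$, is a carrier. This contradicts the minimality of $\dim S$.
\end{proof}

\subsection{Small sections}

Let $T^s\subset T$ be the open set of stable bundles $E_y$, and fix $x_0\in X$. The bundles $E_y\otimes(E_y|_{x_0})^\vee$ form a vector bundle $\cU$ of rank $\varrho=r^2$ on $X\times T^s$. There is a canonical isomorphism $F^*\cU\cong V^*\cU$ over a dense open subset of $T$, where $F$ acts on the factor $X$.

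Choose the curve $B$ of Proposition~\ref{growth} so that a point $b_0\in B$ maps to a stable periodic point. Put $K=k(B)$, and let $E$ be the pull back of $\cU$ to $X_K$. Since $V$ is birational, {\it $E$ is a stratified bundle over $K$}. Its Frobenius descents are the pull backs of $\cU$ by the maps $V^{-n}|_B$. After replacing $B$ by a finite covering, we may assume that the composition factors of all the stratified bundles $\wedge^sE$ are absolutely irreducible.

Let $W$ be a bundle on $X_K$. A {\it section of $W$ with poles at most $\epsilon A$} is a rational section of $W$ on $(X_{L'})_K$, for some finite extension $L'\subset\tL$ of $L$, whose polar divisor is bounded by $\epsilon f^*A$. It gives a rational section on the curve $B_{\tL}$, which is regular outside the {\it constant} points $B(k)$.

A {\it model} of $W$ is a coherent extension to $X\times B$ which is locally free over $X^0\times B$ for some big open $X^0$. Reflexive extensions are models. Let $\cE$ be a reflexive model of $E$ which agrees with $\cU$ over the preimage $B^0$ of $T^s$, up to a twist from $B$. Let $\pi\colon X\times B\to X$ be the projection. We choose the twist so that $\pi_*\cE\neq0$ and $R^1\pi_*\cE=0$. For an effective divisor $D$ on $B$, put $\cP_D=\pi_*\cE(D)$. On $X^0$ we have an exact sequence of vector bundles
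\begin{equation}\label{seq}
0\to\cP_0\to\cP_D\to\pi_*(\cE(D)/\cE)\to0.
\end{equation}

\begin{Lemma}\label{small}
For every $n$ there are sections $s_1,\dots,s_l$ of $E$ with poles at most $q^{-n}A$, with $l$ independent of $n$, such that on $B_{\tL}$:
\begin{enumerate}
\item they generate $E$ outside the constant points;
\item their polar divisors, as sections of $\cE$, have degree $o(q^n)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $S^0\subset S$ be a dense open set over which $f$ is flat with geometrically integral fibres. For almost all stable periodic $y$, the bundle $\cU_y$ is trivial on the geometric generic fibre of $f$. By semicontinuity, $h^0(Y_s,\cU_y)\geq\varrho$ at all points of $S^0\times T^s$.

A non-zero section of a numerically flat bundle on an integral projective variety vanishes nowhere. So whenever $\cU_y$ is numerically flat, $\cU_y|_{Y_s}$ is trivial and $h^0=\varrho$. By Grauert's theorem, $(f\times1)_*\cU$ generates $\cU$ along such fibres.

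Fix an affine open $T^{\rm a}\subset T^s$. After enlarging $A$ once and for all, finitely many sections of $\cU(f^*A)$ on $Y\times T^{\rm a}$ generate $\cU$ along all these fibres. Pull these sections back by $\gamma_n$, and use $V^{n*}\cU\cong F^{n*}\cU$. We obtain sections of $E$ on $Y^{1/q^n}$ with poles at most $q^{-n}A$. They satisfy (1), because the generic point of $\gamma_n(B)$ is flat.

Fix a rational frame of $\cU$. In this frame, the chosen sections and the isomorphism $F^*\cU\cong V^*\cU$ are given by finitely many rational functions on $T$ with coefficients in $\tL$. The pull back of such a function by $\gamma_j$ has degree $O(h_j)$. The coordinates of $s_i$ are obtained by multiplying one matrix for each $j<n$ with one vector for $j=n$. So their degrees are $O(h_0+\dots+h_n)$, which is $o(q^n)$ by Proposition~\ref{growth}.
\end{proof}

\begin{Corollary}\label{dual}
Let $W$ be a stratified subquotient of some $\wedge^sE$. For every $\epsilon>0$, the dual $W^\vee$ is generically spanned by sections with poles at most $\epsilon A$.
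\end{Corollary}

\begin{proof}
Consider the stratified bundles which are generically spanned by such sections for every $\epsilon>0$. This class contains $E$. It contains the objects of rank one, which are numerically trivial and hence trivial on $Y$. It is closed under tensor products and quotients. Since $W^\vee=\wedge^{\operatorname{rk}W-1}W\otimes(\det W)^{-1}$, it is closed under duals, and so under subobjects.
\end{proof}

\subsection{Negativity of the direct images}

\begin{Proposition}\label{neg}
For every effective divisor $D$ on $B$ there is a rational $c>0$ such that $\deg N\leq-c\Lambda$ for all non-zero subspaces $N\subset\cP_D\otimes\bar L$.
\end{Proposition}

\begin{proof}
Embed $\cE$ in a vector bundle $\tilde\cE$ on $X\times B$, as a subbundle over $X\times B^0$. Choose $j$ such that
\begin{equation}\label{jet}
H^0\big(B,\tilde\cE_x(D-jb_0)\big)=0\quad\text{for all }x\in X.
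\end{equation}
Then $\cP_D$ is a subbundle of $J=\pi_*(\cE(D)/\cE(D-jb_0))$ over $X^0$. The bundle $J$ is an iterated extension of copies of $\cU_{b_0}$. By Lemma~\ref{et}(2), it becomes trivial on a finite covering $Y'$ of $Y$.

Let $G$ be the Grassmann bundle of $\cP_D$, for a given dimension, over the preimage of $X^0$ in $Y'$. Trivializing $J$ gives a morphism $g$ from $G$ to a Grassmannian over $k$. A subspace $N$ is an $\bar L$-point of $G$ above the generic point of $Y'$, and $\deg N=-\hgt(g(N))$.

By Noetherian induction, it suffices to prove the inequality on a dense open subset of each subvariety $Z\subset G$ dominating $Y'$. Let $Z'$ be the normalization of $\overline{g(Z)}$ in the algebraic closure of its function field in $k(Z)$. {\it We claim that $X\leftarrow Z\to Z'$ is a carrier.}

Granting this, Lemma~\ref{minimal} shows that $Z\to S$ factors through a rational map $Z'\to S$. The image of $N$ in $S$ is the image of the generic point of $Y$, which has height $\Lambda$. So $\Lambda\leq c'\hgt(g(N))$ on a dense open subset of $Z$, as required.

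To prove the claim, let $Z_1$ be a normal projective model over $\overline{k(Z')}$ of the field $k(Z)\overline{k(Z')}$, with a morphism to $X$. Over the function field of $Z_1$, the tautological subspace contains a non-zero element $s$ whose image in $J$ is a constant vector.

View $s$ as a rational section of $\tilde\cE(D)$ on $Z_1\times B$. A pole of $s$ would have the form $\Gamma\times B$, and the leading term along it would contradict \eqref{jet}. So $s$ is regular. Hence $\cU_b$ has a non-zero section on $Z_1$ for almost all $b\in B^0$, and so do its Frobenius pull backs.

The forward orbit of $B$ is dense in $T$, by the minimality of $\dim T$. By semicontinuity, $\cU_y$ has a non-zero section on $Z_1$ for all $y\in T^s$. For periodic $y$, this means that $\rho_y$ has a non-zero vector fixed by the absolute Galois group $\Pi$ of $k(Z)\overline{k(Z')}$.

Now $\Pi$ is normal in the absolute Galois group of $k(Z)$, whose image in $\pi_1^{\rm et}(X)$ is open. By (b), almost all $\rho_y$ are irreducible on this image, and hence trivial on $\Pi$. This proves the claim.
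\end{proof}

\section{Reduction at the points of the curve}\label{s5}

\subsection{From reductions to symmetric differentials}

Let $\mathcal C\subset\Pic(X)\otimes\mathbb Q$ be the set of classes of which some positive multiple is a line bundle with a non-zero map to some $S^N\Omega^1_X$, $N\geq0$. The set $\mathcal C$ is closed under sums and under passing to smaller classes. By (N), {\it $\mathcal C$ contains no positive multiple of $\Lambda$}.

Let $\cW$ be a model of a bundle $W$ on $X_K$. Let $v\in B(k)$, with local parameter $t$. Write $\cW_v$ for the free $\tL[[t]]$-module obtained from $\cW$, and $\ord_v$ for the corresponding valuation. A vector is {\it primitive} if its order is zero.

Let $e$ be a non-zero section of $W$ over $\tL$, and let $m\geq1$. Let $\cN\subset\cW_v/t^m$ be the submodule generated by the primitive vector $t^{-\ord_ve}e$. Since $\cW/t^m$ is a vector bundle on a big open subset of $X$, we can define
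\[
\delta_v^m(e)=\deg(\cN/t\cN).
\]
Let $\alpha$ be a morphism of models with $\nu=\ord_v\alpha(e)-\ord_ve<\infty$. The map $t^{-\nu}\alpha$ preserves integrality on $\cN$. Hence
\begin{equation}\label{mono}
\delta^{m}_v(e)\leq\delta^{m'}_v(\alpha(e))\quad\text{for }m\geq m'+\nu.
\end{equation}

A family of integers $c_v\geq0$, indexed by $v\in B(k)$, is called {\it finite} if almost all $c_v$ are zero. We use the following remark several times. Suppose that $f_1,\dots,f_n$ are $K$-linearly independent vectors with entries in $k(X\times B)$. Then there is a finite family $c_v$ with
\begin{equation}\label{orth}
\Big|\ord_v\sum\lambda_if_i-\min_i\ord_v\lambda_i\Big|\leq c_v\quad\text{for all non-zero }(\lambda_i)\in K^n.
\end{equation}
To see this, evaluate the $f_i$ at $n$ general points of $X$.

\begin{Proposition}\label{symbol}
Let $W=\wedge^sE$, with a model $\cW$. There is a finite family $m_v$ such that
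\[
\delta_v^m(e)-\epsilon\Lambda\in\mathcal C
\]
for all $v$, all $m>m_v$, all rational $\epsilon>0$ and all non-zero sections $e$ with poles at most $\varrho A$.
\end{Proposition}

The essential point is that $m_v$ does not depend on the degree of inseparability of $e$.

\begin{proof}
(1) {\it Reduction to an irreducible subobject.} Let $0=W_0\subset\dots\subset W_l=W$ be a composition series. There is a model in which the $W_j$ extend to subbundles $\cW_j$ over $X^0\times B$. Indeed, an extension class over $K$ extends to given models after twisting the subobject by a divisor on $B$. By \eqref{mono} we may use this model, at the cost of adding a finite family to $m_v$.

Suppose that the following is known for each quotient $W/W_{j-1}$ in place of $W$, with a common finite family $c_v$:
\begin{quote}
$(*)$\ If $e$ is primitive and lies in $\cW_{1,v}+t^m\cW_v$, where $m=c_v+1$, then $\delta^m_v(e)-\epsilon\Lambda\in\mathcal C$.
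\end{quote}
For an arbitrary primitive $e$, let $\nu_j$ be the order of its image in $\cW/\cW_j$. Thus $\nu_0=0$ and $\nu_l=\infty$. Take the first $j$ with $\nu_j>\nu_{j-1}+c_v$. Then $\nu_{j-1}\leq(l-1)c_v$, and $(*)$ applies to the normalized image of $e$ in $W/W_{j-1}$. By \eqref{mono}, $m_v=lc_v$ works. It remains to prove $(*)$.

(2) {\it Components.} Let $a_i$ be a basis of $L_1/L$, and let $x_1,\dots,x_d$ be a separating transcendence basis of $L/k$. Put $L'=L^{1/q^n}$. Then $L_1L'$ has the $L$-basis $a_ix^\beta$, where $\beta$ runs over $(q^{-n}\mathbb Z\cap[0,1))^d$. A section over $L_1L'$ can be written
\[
e=\sum_ia_ie_i,\qquad e_i=\sum_\beta x^\beta e_{i\beta},
\]
with $e_{i\beta}$ rational sections on $X_K$. The order of $e$ at $v$ is the minimum of the orders of the $e_{i\beta}$.

If $e$ has poles at most $\varrho A$, then {\it the poles of the $e_{i\beta}$ are bounded by a divisor $\Delta$ on $X$ which is independent of $n$}. Indeed, passing from $e$ to $e_i$ adds only a fixed divisor, coming from the basis $a_i$. Next, put $\omega=d\log x_1\wedge\dots\wedge d\log x_d$. The $\beta$-coordinate of $\phi\in L'$ is
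\[
\omega^{-1}\,{\rm Car}^n\big((x^{-\beta}\phi)^{q^n}\omega\big),
\]
where ${\rm Car}$ is the Cartier operator for the $q$-Frobenius. Finally, ${\rm Car}^n$ maps $\omega_X(q^n\Delta')$ to $\omega_X(\Delta')$ for every divisor $\Delta'$.

Let $H$, $H_1$ and $H'$ be the spaces of global sections of $W(\Delta)$, $W_1(\Delta)$ and $W_1^\vee(\Delta)$ on $X_K$. They are finite-dimensional over $K$.

(3) {\it Three finite families.} By \eqref{orth}, there is a finite family $c'_v$ with the following property. An element of $H$ which lies in $\cW_{1,v}+t^m\cW_v$ is congruent modulo $t^{m-c'_v}$ to an element of $H_1$.

The ring of differential operators of $L$ is the union of the rings $\cD^{(j)}=\End_{L^{q^j}}(L)$. Since $W_1$ is absolutely irreducible, a non-zero $z\in H_1\otimes\bar K$ generates it generically under these operators. So the bilinear equations $\langle z^\vee,Dz\rangle=0$ have no common zero on $\mathbb P(H')\times\mathbb P(H_1)$ over $\bar K$. Finitely many of them suffice, say with $D\in\cD^{(n_0)}$.

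The Nullstellensatz and \eqref{orth} now give a finite family $c''_v$ with the following property. For all primitive $z\in H_1$ and $z^\vee\in H'$,
\begin{equation}\label{nonzero}
\ord_v\langle z^\vee,Dz\rangle\leq c''_v\quad\text{for some }D\in\cD^{(n_0)}.
\end{equation}

Put $n_1=n_0+d$. The bundle $W_1$ descends along $F^{n_1}$. Compare $\cW_1$ with the pull back of a model of this descent. We find a finite family $c'''_v$ such that, for every $n$, all $L^{q^{n_1}}$-linear endomorphisms of $L'$ map $\cW_1\otimes L'[[t]]$ into $t^{-c'''_v}\cW_1\otimes L'[[t]]$.

Put $c_v=c'_v+c''_v+c'''_v$ and $m=c_v+1$.

(4) {\it A non-zero pairing.} Let $e$ be as in $(*)$. We may assume $\epsilon\leq\varrho$. By Corollary~\ref{dual}, there is a primitive section $e^\vee$ of $W_1^\vee$ with poles at most $\epsilon A$. Choose $n$ such that $e$ and $e^\vee$ are defined over $L_1L'$.

Let $\mathcal S\subset\cW_1\otimes L'[t]/t^m$ be the submodule generated by the classes of the $e_i$. An operator $D$ on $L'$ of order less than $q^{n+n_1}$ is $L^{q^{n_1}}$-linear. So for $z\in\mathcal S$ the element
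\[
[D,z]=\langle e^\vee,Dz\rangle\in t^{-c'''_v}\tL[[t]]\big/t^{m-c'''_v}\tL[[t]]
\]
is well defined. We show that this pairing is not zero.

Choose primitive components $e_{i\beta}$ of $e$ and $e^\vee_{j\gamma}$ of $e^\vee$. Modulo $t^{m-c'_v}$, the vector $e_{i\beta}$ is a primitive element of $H_1$. By \eqref{nonzero}, there is $D\in\cD^{(n_0)}$ such that $\langle e^\vee_{j\gamma},De_{i\beta}\rangle$ has order at most $c''_v$. Here we use $m-c'_v-c'''_v>c''_v$.

Let $\tilde D$ be the composite of the $\beta$-coordinate $L'\to L$ with $D$. It is an $L^{q^{n_0}}$-linear endomorphism of $L'$, so its order is less than $dq^{n+n_0}\leq q^{n+n_1}$. It satisfies $\tilde De_i=De_{i\beta}$. Thus $\langle e^\vee_{j\gamma},De_{i\beta}\rangle$ is a component of $[\tilde D,e_i]$, and $[\tilde D,e_i]\neq0$.

(5) {\it The symbol.} Let $N\geq0$ be the least order of an operator $D$ with $[D,\mathcal S]\neq0$. For $D$ of order $N$ and $\phi\in L'$, the commutator $D\phi-\phi D$ has smaller order. So $[D,\phi z]=\phi[D,z]$. We obtain a non-zero $L'[t]$-linear map
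\[
\sigma\colon\mathcal S\longrightarrow S^N\Omega^1_{L'}\otimes_{L'}t^{-c'''_v}\tL[[t]]\big/t^{m-c'''_v}\tL[[t]].
\]
The stratification is regular on $X_K$, and hence on its pull back to $X_{L'}$. So at each place, $\sigma$ maps integral vectors to tensors whose poles, relative to $S^N\Omega^1_{X_{L'}}$, are bounded by those of $e^\vee$. Extend $\sigma$ linearly to $\mathcal S\otimes_{L'}\tL$. The bound on poles persists, because the integral vectors of this space are spanned by those of $\mathcal S$.

The module $\mathcal S\otimes\tL$ is generated by the conjugates of $e$ under ${\rm Gal}(L_1/L)$. So $\sigma$ is non-zero on a conjugate $\cN'$ of $\cN$. The coefficient of the lowest power of $t$ that occurs in $\sigma(\cN')$ gives a non-zero map
\[
\cN'/t\cN'\longrightarrow S^N\Omega^1_{X_{L'}}\otimes\tL
\]
with poles at most $\epsilon A$.

Raise this map to a power to clear denominators, and take the norm \eqref{norm} down to $X_{L'}=X^{1/q^n}$. As a scheme $X^{1/q^n}$ is $X$, and this identification only multiplies degrees by $q^n$. Hence $\delta_v^m(e)-\epsilon\Lambda\in\mathcal C$, which is $(*)$.
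\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We show that the counterexample of Section~\ref{s3} cannot exist. Choose one finite family $m_v$ which satisfies Proposition~\ref{symbol} for all the models $\wedge^s\cE$. Put $D_0=\varrho\sum m_v\,v$, and let $c>0$ be the constant of Proposition~\ref{neg} for $D_0$. These choices are made before $n$, which will be large.

We now work on the curve $B_{\tL}$. For a sheaf $u$ with $\cE\subset u\subset\cE(D)$, the sequence \eqref{seq} gives
\begin{equation}\label{degs}
\deg H^0(u)=\deg\cP_0+\deg(u/\cE).
\end{equation}

(1) {\it A sheaf $u$ whose sections have degree at least $-o(1)\Lambda$.} Let $\cE'$ be the sheaf generated by the sections $s_1,\dots,s_l$ of Lemma~\ref{small}. It lies in $\cE(D_1)$ for a constant divisor $D_1$ of degree $o(q^n)$, and it has non-negative degree. So $\cE(D_1)/\cE'$ has length $o(q^n)$, and it is supported at constant points. Moreover, all quotients of the kernel of $\cO^l\to\cE'$ have degree at least $-o(q^n)$.

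Hence there is a constant divisor $D_2$ of degree $o(q^n)$ such that $u=\cE'(D_2)$ contains $\cE$, and such that $H^0(u)$ is spanned by the $\phi s_i$ with $\phi\in H^0(B,\cO(D_2))$. Thus $H^0(u)$ has a basis of $o(q^n)$ vectors, each with poles at most $q^{-n}A$. This gives
\[
\deg H^0(u)\geq-o(1)\Lambda .
\]

(2) {\it A bounded sheaf $u'$.} At each $v$, choose a basis $f_1,\dots,f_\varrho$ of $\cE_v$ such that
\[
u_v=\bigoplus_jt^{-b_j}\tL[[t]]f_j,\qquad b_1\geq\dots\geq b_\varrho\geq b_{\varrho+1}=0.
\]
Define $u'$ with the same bases and with exponents $b'_j$, where $b'_{\varrho+1}=0$ and $b'_j-b'_{j+1}=\min(b_j-b_{j+1},m_v)$. Then $\cE\subset u'\subset\cE(D_0)$. So $\deg H^0(u')\leq-c\Lambda$ by Proposition~\ref{neg}. For large $n$, \eqref{degs} gives
\begin{equation}\label{gain}
\deg(u/\cE)-\deg(u'/\cE)\geq\tfrac c2\Lambda .
\end{equation}

(3) {\it The graded pieces.} Filter $u_v/\cE_v$ by the order of the pole. The steps are indexed by the pairs $(s,m)$ with $1\leq s\leq\varrho$ and $1\leq m\leq b_s-b_{s+1}$. The pair $(s,m)$ corresponds to the pole order $i=b_{s+1}+m$. Multiplication by $t^i$ identifies this step of the filtration with
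\[
Q(s,m)=\big\langle f_1,\dots,f_s,\ t^{i-b_j}f_j\ (j>s)\big\rangle\subset\cE_v/t^i .
\]
The graded piece is the image of $Q(s,m)$ in $\cE_v/t$, with the quotient integral structure. It has the basis $f_1,\dots,f_s$. Call its degree $\delta_v(s,m)$. Then $\deg(u/\cE)$ is the sum of all the $\delta_v(s,m)$.

Define $Q'(s,m)$ and $\delta'_v(s,m)$ in the same way for $u'$. The pairs that occur for $u'$ are those pairs for $u$ which have $m\leq m_v$. For such a pair, put $i'=b'_{s+1}+m$. Then $i'\leq i$, and $i'-b'_j\leq i-b_j$ for $j>s$. So reduction modulo $t^{i'}$ maps $Q(s,m)$ into $Q'(s,m)$. Hence $\delta_v(s,m)\leq\delta'_v(s,m)$, and \eqref{gain} yields
\begin{equation}\label{deep}
\sum_v\ \sum_{s,\ m>m_v}\delta_v(s,m)\geq\tfrac c2\Lambda .
\end{equation}

(4) {\it The remaining terms.} Fix a term of \eqref{deep}. Up to a power of $t$, the $s_i$ generate $u_v$. Among the wedge products of $s$ of these sections, choose one, $e$, of least order at $v$. It has poles at most $\varrho A$. After normalization, it is a unit times $f_1\wedge\dots\wedge f_s$ modulo $t^{b_s-b_{s+1}}$, and therefore modulo $t^m$.

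Since $i-b_j\geq m$ for $j>s$, the wedge product of any $s$ elements of $Q(s,m)$ lies, modulo $t^m$, in the module $\cN$ generated by $f_1\wedge\dots\wedge f_s$. Wedge products preserve integrality. So $\delta_v(s,m)\leq\delta_v^m(e)$.

By Proposition~\ref{symbol}, $\delta_v(s,m)-\epsilon\Lambda\in\mathcal C$ for every rational $\epsilon>0$. The sum \eqref{deep} is finite. Adding its terms with $\epsilon$ small enough gives $\frac c4\Lambda\in\mathcal C$, which contradicts (N).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Assume (N). A continuous representation $\rho$ can be conjugated into ${\rm GL}_r(\mathbb F[[t]])$ for a finite field $\mathbb F\subset k$. Its reductions modulo the powers of $t$ define compatible bundles on the schemes $X_{k[t]/t^n}$. By Grothendieck's existence theorem, these come from a bundle $\mathcal V$ on $X_{k[[t]]}$.

The special fibre of $\mathcal V$ is \'etale trivial. So its generic fibre is strongly semistable with numerically trivial Chern classes, and hence numerically flat. Apply Theorem~\ref{main}(2) over $\overline{k((t))}$. The generic fibre becomes trivial on a finite \'etale covering, which comes from a covering $X'$ of $X$.

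Thus $H^0(X'_{k[[t]]},\mathcal V)$ has rank $r$. This module consists of the $\pi_1^{\rm et}(X')$-invariant vectors in $k[[t]]^r$. So $\rho$ is trivial on $\pi_1^{\rm et}(X')$, and its image is finite.
\end{proof}

\end{document}
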